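\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumerate}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\ii}{\mathrm i}
\newcommand{\e}{\varepsilon}
\newcommand{\mm}{\mathsf m}
\DeclareMathOperator{\ad}{ad}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Positivity of the Bethe roots of simply-laced affine opers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
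We consider the generalized spectral determinants of the ground state $\widehat{\mf g}$-valued connection, for $\mf g$ of $ADE$ type. We prove that all their zeros are positive and simple, and that they solve the Bethe Ansatz equations with consecutive quantum numbers. This holds for every exponent $M>0$ of the potential and in the optimal range of the twist. For $M>1$ the zeros are, up to scale, the only positive solution with these quantum numbers, and they are the scaling limit of the lattice Bethe roots.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The ODE/IM correspondence of \cite{DT,BLZ} identifies the spectrum of a radial anharmonic oscillator with the ground state Bethe roots of the quantum KdV model. It has two ingredients. The first is algebraic: the spectral determinant satisfies the Bethe Ansatz equations. The second is analytic, and selects the ground state among the solutions of these equations: the eigenvalues are positive and simple, and carry consecutive quantum numbers.

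The algebraic ingredient was extended to type $A_n$ and to the classical Lie algebras in \cite{DDT1,DDMST}, and was recast in terms of affine opers in \cite{FF}. For a simply-laced Lie algebra $\mf g$ with Coxeter number $h$, Masoero, Raimondo and Valeri \cite{MRV} studied the connection
\begin{equation}\label{L}
\mc L=\partial_x+\frac{\ell}{x}+e+(x^{Mh}-E)\,e_0,\qquad M>0,
\end{equation}
where $\ell$ lies in the Cartan subalgebra. For an element $w=w_\ell$ of the Weyl group, they defined the spectral determinant $Q^{(i)}(E)$ as the coefficient of the Frobenius solution of weight $w\omega_i$ in the subdominant solution of the $i$-th fundamental representation. For generic $\ell$ and $Mh\in\N$ they proved the $Q\widetilde Q$-system. Assuming that certain functions have no common zeros, they deduced that each zero $E^*$ of $Q^{(i)}$ satisfies
\begin{equation}\label{BA}
\prod_{j}\Omega^{\beta_jC_{ij}}\frac{Q^{(j)}(\Omega^{C_{ij}/2}E^*)}{Q^{(j)}(\Omega^{-C_{ij}/2}E^*)}=-1,
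\qquad \Omega=e^{\frac{2\pi\ii M}{M+1}},\quad \beta_j=-\frac{w\omega_j(\ell+\rho)}{Mh}.
\end{equation}
Here $C$ is the Cartan matrix and $\rho$ the Weyl vector.\footnote{Our $\beta_j$ agrees with \cite{DDMST} and is $-2$ times the value printed in \cite{MRV}. If $\frac{M+1}{Mh}\in\N$, the left side of \eqref{BA} acquires an explicit exponential factor; see \eqref{a} and Example \ref{ex}.}
These functional relations have since been extended to non simply-laced algebras and to excited states \cite{MRV2,FH,MR1,MR2}, and interpreted through flags and $q$-opers \cite{ESV,Ze}.

Much less is known about the analytic ingredient, because in higher rank the spectral problem is not self-adjoint. Dorey, Dunning and Tateo \cite[Section 6]{DDT1} assumed in type $A_n$ that all zeros are positive, expected this to hold in some range of the parameters, and tested the consequences numerically. The identification with the ground state is the main claim of \cite{DDMST}. The rigorous results of Avila \cite{Av} and of Conti and Masoero \cite{CM} concern type $A_1$. In higher rank we know of no earlier proof of reality, even for $A_2$, except in special cases that reduce to a self-adjoint problem.

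\medskip
In this paper we supply the analytic ingredient for all simply-laced $\mf g$. Let $M>0$, let $w$ be any element of the Weyl group, and let $\ell$ be real with
\begin{equation}\label{range}
(w\beta)(\ell+\rho)>-h\qquad\text{for all positive roots }\beta .
\end{equation}
This includes every real $\ell$ with $w=w_\ell$, and $\ell=0$ with every $w$. No genericity is assumed. Our main result, Theorem \ref{main}, states that \emph{all zeros $E_{i,0}<E_{i,1}<\cdots$ of each $Q^{(i)}$ are positive and simple, that \eqref{BA} holds at each of them, and that the logarithm of its left side at $E_{i,m}$ equals $2\pi\ii(m+\frac12)$.} We also prove the following.
\begin{enumerate}[(i)]
\item The range \eqref{range} is optimal: at every point of its boundary the smallest zero tends to $0$ (Theorem \ref{sharp}).
\item The large $E$ asymptotics proposed in \cite[(5.16)]{DDT1} and \cite{DDMST} hold (Theorem \ref{asy}).
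\item For complex $\ell$ whose real part satisfies \eqref{range}, the equations \eqref{BA} hold outside a proper analytic subset (Corollary \ref{complex}). This removes the assumption made in \cite{MRV}.
\item For $M>1$, the $E_{i,m}$ form the only positive solution with these quantum numbers, up to a common factor and with no growth condition. They are the scaling limit of the Bethe roots of the spin chain (Theorem \ref{ground}).
\end{enumerate}

The main result is proved by deforming $M$ and $\ell$. A zero can leave the positive axis only through $0$, at infinity, or after a collision. We exclude the first by the Bruhat decomposition, the second by WKB estimates, and the third by the Bethe Ansatz itself. The deformation starts from $M=2$ and a large $\ell+\rho$ in the Coxeter plane, where the WKB exponents are explicit.

\medskip
Section \ref{s2} contains the Lie theory we need. In Section \ref{s3} we analyse the two singular points and define the spectral determinants in the whole range \eqref{range}. In Section \ref{s4} we use the $\Psi$-system to show that they do not vanish at $E=0$. Section \ref{s5} gives the functional relations and the asymptotics, and Section \ref{s6} the main theorem. Section \ref{s7} treats uniqueness and the lattice limit, and Section \ref{s8} the $\mf g$-Airy function.

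We do not prove (iv) for $M\le1$; in that range we only show that the zeros are the analytic continuation in $M$ of the solution characterized for $M>1$. The term ground state always refers to a solution of the Bethe Ansatz equations. The $Q$-operators of the field theory are not considered.

\section{The connection and the cyclic element}\label{s2}

\subsection{Notation}
Let $\mf g=\mf n_-\oplus\mf h\oplus\mf n_+$ be simple of $ADE$ type, with Chevalley generators $e_i,\alpha_i^\vee,f_i$ $(i\in I)$, simple roots $\alpha_i$, fundamental weights $\omega_i$ and highest root $\theta$. Put $e=\sum e_i$ and $f=\sum f_i$, and define $\rho\in\mf h$ by $\alpha_i(\rho)=1$. Let $G$ be the simply connected group, with subgroups $N_\pm\subset B_\pm$ and Weyl group $W$. The incidence matrix is $B=2-C$, and $j\sim i$ means $B_{ij}=1$. Choose signs $\sigma_i=\pm1$ with $\sigma_1=1$ and $\sigma_j=-\sigma_i$ for $j\sim i$. Let $\lambda_i>0$, with $\lambda_1=1$, be the Perron--Frobenius vector:
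\[
\sum_{j\sim i}\lambda_j=2\cos(\pi/h)\,\lambda_i .
\]

Let $V_i$ be the fundamental representation, $v_i$ its highest weight vector, and $v_i^*$ the corresponding coordinate functional. There is a morphism $\mm_i:\bigwedge^2V_i\to\bigotimes_{j\sim i}V_j$ sending $f_iv_i\wedge v_i$ to $\otimes_{j\sim i}v_j$. These two vectors span the top weight spaces, of weight $2\omega_i-\alpha_i$ \cite[Section 2]{MRV}.

\subsection{The cyclic element}
Set
\[
u_\pm=\sum_{\sigma_i=1}\lambda_i\alpha_i^\vee+e^{\pm\pi\ii/h}\sum_{\sigma_i=-1}\lambda_i\alpha_i^\vee .
\]
As in \cite[Section 4]{MRV}, we normalize $e_0\in\mf g_{-\theta}$ so that $e+e_0$ is conjugate to $u_+$, and we let \eqref{L} act on $V_i$ with $e_0$ replaced by $\sigma_ie_0$. Let $\dot w_0$ be a representative of the longest element $w_0\in W$ that maps $e$ to $f$, and let $f_0\in\mf g_\theta$ be the image of $e_0$.

We use the following result \cite[Proposition 4.4]{MRV}. The semisimple element $\Lambda_i=f+\sigma_if_0$ has on $V_i$ the simple eigenvalue $\lambda_i$, all its other eigenvalues have smaller real part, and the corresponding eigenvectors $\psi_i$ satisfy
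\begin{equation}\label{psi}
\mm_i\big(e^{-\pi\ii\rho/h}\psi_i\wedge e^{\pi\ii\rho/h}\psi_i\big)=c_i\otimes_{j\sim i}\psi_j,\qquad c_i\ne0 .
\end{equation}
We need to deform $\Lambda_i$ in the direction of the dominant element
\[
P_0=e^{-\pi\ii/2h}u_++e^{\pi\ii/2h}u_-=2\cos(\pi/2h)\sum_i\lambda_i\alpha_i^\vee .
\]

\begin{lemma}\label{gap}
Let $t\ge0$ and $p\in\C\setminus(-\infty,-2t^h]$. Then $tP_0+f+\sigma_ipf_0$ has on $V_i$ a simple eigenvalue whose real part is strictly larger than that of all the others.
\end{lemma}

\begin{proof}
The product of the simple reflections with $\sigma_j=-1$ maps $u_\pm$ to $u_\mp$. The product of those with $\sigma_j=1$ maps $u_\pm$ to $e^{\pm2\pi\ii/h}u_\mp$. Hence a homogeneous invariant polynomial $J$ of degree $d\le h$ satisfies
\[
J(yu_++y'u_-)=c_J\,(yy')^{d/2}+\delta_{dh}J(u_+)(y^h+y'^h),
\]
with $c_J=0$ for odd $d$. Conjugation by $\exp(\C\rho)$ shows that $J(H+f+pf_0)$ is homogeneous of degree $d$, if $H\in\mf h$ has degree $1$ and $p$ has degree $h$. Therefore
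\begin{equation}\label{inv}
J(H+f+pf_0)=J(H)+\delta_{dh}J(u_+)\,p .
\end{equation}
The invariants are generated in degrees at most $h$. So our element has the same characteristic polynomial as $H=yu_++y'u_-$, provided $yy'=t^2$ and $y^h+y'^h=\sigma_ip$.

These equations have a solution $y=|y|e^{-\ii\varphi/h}$, $y'=|y'|e^{\ii\varphi/h}$ with $0\le\varphi\le\pi$. A direct computation gives
\[
\Re\alpha_j(H)=2\lambda_j\sin\frac\pi h\,(|y|+|y'|)\cdot
\begin{cases}\sin\frac{\pi-\varphi}{h},&\sigma_j=1,\\ \sin\frac{\varphi}{h},&\sigma_j=-1.\end{cases}
\]
All these numbers are non-negative. The one with $j=i$ vanishes only if $p=-|y|^h-|y'|^h\le-2t^h$, which is excluded. Since every weight of $V_i$ other than $\omega_i$ is $\le\omega_i-\alpha_i$, the eigenvalue $\omega_i(H)$ is as claimed.
\end{proof}

We have $r^{-\rho}(f+\sigma_ir^hf_0)r^\rho=r\Lambda_i$. By the case $t=0$ and continuity in $r$, the eigenvalue $r\lambda_i$ of $r\Lambda_i$ has strictly largest real part when $|\arg r|<\pi/h$. Hence
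\begin{equation}\label{bdd}
\|e^{r(\Lambda_i-\lambda_i)}\|\le C\quad\text{on }V_i,\qquad |\arg r|\le\pi/h .
\end{equation}
Here and below $C$ denotes a constant. Note also that $J(u_+)=J(u_-)$ is real for real $J$, so \eqref{inv} shows that $f_0$ lies in the split real form. We take $\psi_i$ real.

\subsection{A normal form of the connection}
We use coordinates like those of \cite{FF,MR1}. Put
\[
k=\frac1{M+1},\qquad \mu=\frac{M+1}{Mh}=\frac1{h(1-k)},\qquad q=\Omega^{1/2}=e^{\pi\ii(1-k)},
\]
\[
e^s=(k/h)^hx^{h/k},\qquad z=(k/h)^{1/\mu}E,\qquad P=\frac kh\,w^{-1}(\ell+\rho).
\]
The gauge transformation $(kx/h)^{-\rho}$ turns \eqref{L} into $\partial_s+wP+e+(e^s-ze^{ks})e_0$. Two elements of $e+\mf h+\mf n_-$ with the same invariants are conjugate by a unique element of $N_-$, which depends polynomially on them \cite{Ko}, and $N_-$ fixes $e_0$. So we may replace $wP$ by $w_0P$. After applying $\dot w_0$ we obtain the equation
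\begin{equation}\label{ode}
\Psi'+(P+f+\sigma pf_0)\Psi=0,\qquad p=e^s-ze^{ks},\qquad s\in\C,
\end{equation}
where the \emph{sign} $\sigma$ is $\sigma_i$ in $V_i$. Condition \eqref{range} defines the convex set
\[
\mc D=\{(k,P):\ 0<k<1,\ P\text{ real},\ \beta(P)>-k\text{ for all roots }\beta>0\}.
\]
We write $\mc D_\C$ for the set of $(k,P)$ with $(k,\Re P)\in\mc D$.

For $n\in\mathbb Z$ and any function of $(s,z)$, put $\Psi^{[n]}(s,z)=\Psi(s+\pi\ii n,q^nz)$. If $\Psi$ solves \eqref{ode} with sign $\sigma$, then $\Psi^{[n]}$ solves it with sign $(-1)^n\sigma$.

\section{Asymptotic Analysis}\label{s3}

\subsection{The irregular singularity}
The next lemma is the argument of \cite[Section 3]{MRV}, with uniform constants.

\begin{lemma}\label{wkb}
Suppose that, along a path $\Gamma$ going to infinity, a branch $r$ of $p^{1/h}$ satisfies
\[
|\arg(r\,ds)|\le\frac\pi h,\qquad 1\le|r|\to\infty,\qquad |P|+\Big|\frac{r'}r\Big|+\Big|\frac{r''}r\Big|+\int_\Gamma\Big|\frac{ds}r\Big|\le C_0 .
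\]
Let $S$ be a primitive of $r$. For a solution $\Psi$ in $V_i$ with sign $\sigma_i$, put $\widehat\Psi=e^{\lambda_iS}r^{-\rho}\Psi$. Then, with $C$ depending only on $C_0$ and $\mf g$:
\begin{enumerate}[(a)]
\item $|\widehat\Psi(s)|\le C|\widehat\Psi(s')|$ whenever $s$ precedes $s'$ on $\Gamma$;
\item exactly one solution has $\widehat\Psi\to\psi_i$, and it satisfies
\[
|\widehat\Psi(s)-\psi_i|\le C\Big(|r(s)|^{-1}+\int_s^\infty|ds/r|\Big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Write $P+(r'/r)\rho=\sum y_j\alpha_j^\vee$ and put $Y=\sum y_je_j$, so that $[Y,\Lambda_i]=P+(r'/r)\rho$. Then $U=e^{-Y/r}\widehat\Psi$ satisfies
\begin{equation}\label{U}
U'+\big(r(\Lambda_i-\lambda_i)+A\big)U=0,\qquad \|A\|\le C/|r| .
\end{equation}
By \eqref{bdd}, the kernel $\mc E(s,s')=e^{(S(s')-S(s))(\Lambda_i-\lambda_i)}$ is bounded when $s$ precedes $s'$. Gronwall's inequality gives (a), and hence uniqueness in (b). The Volterra equation $U(s)=\psi_i+\int_s^\infty\mc E(s,s')A(s')U(s')\,ds'$ is solved by iteration, which gives existence and the estimate.
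\end{proof}

For $\Re s$ large, let $r=e^{s/h}(1-ze^{(k-1)s})^{1/h}$ and define the action
\[
S(s,z)=\sum_{m\ge0}\binom{1/h}{m}(-z)^mS_m(s),\qquad S_m(s)=\frac{e^{(1-k)(\mu-m)s}}{(1-k)(\mu-m)},
\]
with $S_\mu(s)=s$ if $\mu\in\N$. When $k$ varies near a value for which $\mu=m\in\N$, we tacitly replace $S_m(s)$ by $S_m(s)-S_m(0)$. This adds a real polynomial in $z$ to $S$ and makes $S$ analytic in $k$. In all cases
\[
R(z)=2\cos(\pi/h)\,S-S^{[1]}-S^{[-1]}
\]
is a real polynomial in $z$, independent of $s$. For the unmodified action, $R=0$ if $\mu\notin\N$, and $R=2\pi\sin(\pi/h)\binom{1/h}{\mu}(-z)^\mu$ if $\mu\in\N$.

\begin{proposition}\label{sub}
For $0<k<1$ and $P\in\mf h$ there is a unique solution $\Psi_i(s,z)$ in $V_i$, with sign $\sigma_i$, such that
\begin{equation}\label{subd}
\Psi_i=e^{-\lambda_iS}r^\rho(\psi_i+o(1)),\qquad \Re s\to+\infty,\quad|\Im s|\le\pi .
\end{equation}
It is entire in $(s,z,P)$, analytic in $k$, and real for real arguments.
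\end{proposition}

\begin{proof}
Let $y=e^{s/h}$, with $|y|$ large and $|\arg y|\le\pi/h$. On the ray $y+[0,\infty)$ we have $r\,ds=h(1+o(1))\,dy$ and $\int|ds/r|\le C/|y|$, so Lemma \ref{wkb} applies. In the variable $y$, equation \eqref{U} has bounded coefficients, and the constant $\psi_i$ solves it up to $O(y^{-2})$. By Gronwall's inequality on vertical segments, if $U\to\psi_i$ on one of these rays then $U\to\psi_i$ on all of them. So all rays give the same solution, and \eqref{subd} follows. The Volterra series converges locally uniformly in the parameters, also for complex $k$ near $(0,1)$, which gives analyticity. Reality follows from uniqueness.
\end{proof}

\subsection{The regular singularity}
Let $\partial=a\partial_a+kb\partial_b$. Under the substitution $(a,b)=(\sigma e^s,\sigma ze^{ks})$ it becomes $\partial_s$.

\begin{lemma}\label{frob}
For $(k,P)\in\mc D_\C$ there is a $B_+$-valued function $g(a,b)$, holomorphic near $(0,0)$ and with $g(0,0)=1$, such that
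\[
g\,\big(\partial+P+f+(a-b)f_0\big)\,g^{-1}=\partial+P+F(a,b),\qquad F\in\mf n_- .
\]
It is analytic in $(k,P)$, and real for real arguments.
\end{lemma}

\begin{proof}
For $X\in\mf n_+$ let $\mc AX$ be the $\mf n_+$-component of $[P+f,X]$. The operator $\mc A$ is triangular, with eigenvalues $\beta(P)$, $\beta>0$. The gauge transformation $e^X$ removes the $\mf n_+$-component of the connection if and only if
\[
(\partial+\mc A)X=(a-b)f_0+\mc N(X),
\]
where $\mc N$ is a polynomial without constant or linear terms. Put
\begin{equation}\label{Xi}
\Xi=-(k+\mc A)^{-1}f_0,\qquad X=b\,\Xi+\widetilde X,
\end{equation}
where the power series $\widetilde X$ contains neither of the monomials $1$ and $b$. The equation becomes
\begin{equation}\label{fix}
\widetilde X=(\partial+\mc A)^{-1}\big(af_0+\mc N(b\,\Xi+\widetilde X)\big).
\end{equation}
On the remaining monomials the eigenvalues of $\partial$ are at least $\min(1,2k)>k$. So $(\partial+\mc A)^{-1}$ is bounded for the norm $\sum|\widetilde X_{mn}|\delta^{m+n}$, and \eqref{fix} is a contraction on a small ball if $\delta$ is small. This is locally uniform in $(k,P,\Xi)$, for complex $k$ near $(0,1)$, and even where $\Re\beta(P)=-k$ for some $\beta$, provided $\Xi$ is treated as an independent parameter.

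The Cartan part of the new connection is $P+H(a,b)$ with $H(0,0)=0$. We take $g=e^{\partial^{-1}H}e^X$.
\end{proof}

For a solution $\Psi$ in $V_i$ with sign $\sigma$, the number
\[
\xi_i(\Psi)=e^{\omega_i(P)s}\big\langle v_i^*,\,g(\sigma e^s,\sigma ze^{ks})\Psi(s)\big\rangle,\qquad \Re s\ll0,
\]
does not depend on $s$. We define the \emph{spectral determinants} by
\[
Q_i(z)=\xi_i(\Psi_i).
\]
They are entire in $z$, analytic on $\mc D_\C$, and real for real $z$ and $P$. The definition gives
\begin{equation}\label{shift}
\xi_i(\Psi_i^{[n]})=e^{-\pi\ii n\,\omega_i(P)}Q_i(q^nz).
\end{equation}

\begin{remark}\label{same}
Let $Mh\in\N$ and let $\ell$ be generic. In the original variables, $\xi_i$ is a non-zero solution of the equation adjoint to \eqref{L}. It equals $x^{w\omega_i(\ell)}$ times a function meromorphic at $x=0$, whose Laurent coefficients are polynomials in $E$. By non-resonance it is a multiple of $x^{w\omega_i(\ell)}(v^*_{w\omega_i}+O(x))$, where $v^*_{w\omega_i}$ extracts the component of weight $w\omega_i$. The factor is a polynomial in $E$ without zeros, hence a constant. So $Q_i(z)$ is the function $Q^{(i)}(E)$ of \cite{MRV}, up to a constant and, if $\mu\in\N$, a zero-free factor due to the choice of the action.
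\end{remark}

\section{The $\Psi$-system}\label{s4}

The following is the $\Psi$-system of \cite{MRV}, with the factor needed when $\mu\in\N$.

\begin{proposition}
For $0<k<1$ and $P\in\mf h$,
\begin{equation}\label{Psi}
\mm_i\big(\Psi_i^{[-1]}\wedge\Psi_i^{[1]}\big)=c_i\,e^{\lambda_iR(z)}\otimes_{j\sim i}\Psi_j .
\end{equation}
\end{proposition}

\begin{proof}
Both sides solve \eqref{ode} with sign $-\sigma_i$. Since $r^{[\pm1]}=e^{\pm\pi\ii/h}r$, formulas \eqref{subd} and \eqref{psi} show that they have the same leading term as $s\to+\infty$. Lemma \ref{wkb}(a) bounds a propagator, so it extends to tensor products. Hence the difference vanishes.
\end{proof}

Now let $z=0$, so that \eqref{ode} is $2\pi\ii$-periodic and does not involve $k$. Put $\Phi_i=\Psi_i$ if $\sigma_i=1$ and $\Phi_i=\Psi_i^{[-1]}$ if $\sigma_i=-1$. All the $\Phi_i$ solve the equation with sign $+1$. Let $\mc M\in G$ be its monodromy, so that $\Phi^{[\pm2]}(0)=\mc M^{\pm1}\Phi(0)$ for every solution $\Phi$. That the $\Phi_i$ define a flag is known \cite{ESV,Ze}. We show that this flag is opposite to every flag fixed by $\mc M$.

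\begin{lemma}\label{opp}
Let $z=0$ and let $P\in\mf h$ be arbitrary. If $\gamma\in G$ and $\gamma\mc M\gamma^{-1}\in B_-$, then $\langle v_i^*,\gamma\Phi_i(0)\rangle\ne0$ for all $i$.
\end{lemma}

\begin{proof}
The set $\mc C=\{(t_i\,g_0v_i)_{i\in I}:t_i\in\C,\ g_0\in G\}$ is $G$-stable, and it is closed because $G/B_+$ is compact. We first show that $(\Phi_i(s))_i\in\mc C$.

On the line $\Im s=\pi/2$, the leading term of $\Phi_i$ is a scalar multiple of $r^\rho\phi_i$, where $\phi_i=\psi_i$ if $\sigma_i=1$ and $\phi_i=e^{-\pi\ii\rho/h}\psi_i$ otherwise. The semisimple element $e^{\pi\ii/2h}(f+f_0)$ is conjugate to $e^{\sigma_i\pi\ii/2h}\Lambda_i$, and $\phi_i$ is the eigenvector of its eigenvalue of strictly largest real part. Conjugating this element into $\mf h$, with dominant real part, we see that $(\phi_i)_i\in\mc C$. Consider the solutions that equal the leading terms at $s=t+\pi\ii/2$. They lie in $\mc C$, and by Lemma \ref{wkb}(a) they converge to $(\Phi_i)_i$ as $t\to+\infty$.

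By the Bruhat decomposition there is therefore one $u\in W$ with $\gamma\Phi_i(0)\in\C^*N_-\dot uv_i$ for all $i$. Thus $\gamma\Phi_i(0)$ has a non-zero component of weight $u\omega_i$, and all its weights are $\le u\omega_i$. By the hypothesis on $\gamma$, the same holds for $\gamma\Phi_i^{[\pm2]}(0)$. By \eqref{Psi}, $\mm_i(\Phi_i\wedge\Phi_i^{[-2\sigma_i]})$ is a non-zero multiple of $\otimes_{j\sim i}\Phi_j$. Comparing weights gives $u(2\omega_i-\alpha_i)\le2u\omega_i$. So $u\alpha_i>0$ for all $i$, and $u=1$.
\end{proof}

\begin{corollary}\label{nz}
Let $P\in\mf h$, and let $g(a)$ be a holomorphic $G$-valued germ that transforms $a\partial_a+P+f+af_0$ into $a\partial_a+P+F(a)$ with $F\in\mf n_-$. Then the constants $e^{\omega_i(P)s}\langle v_i^*,g(\sigma_ie^s)\Psi_i(s,0)\rangle$ are non-zero. In particular, $Q_i(0)\ne0$ on $\mc D_\C$.
\end{corollary}

\begin{proof}
In the new gauge the monodromy lies in $B_-$. Apply Lemma \ref{opp}, with $\gamma$ equal to the transport from $0$ to some $s\ll0$ followed by $g(e^s)$.
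\end{proof}

\section{The $Q$-system}\label{s5}

Put $\Pi_i(z)=e^{\lambda_iR(z)}\prod_{j\sim i}Q_j(z)$ and
\begin{equation}\label{a}
\mf a_i(z)=e^{-2\pi\ii\alpha_i(P)}\,\frac{Q_i(q^2z)\,\Pi_i(q^{-1}z)}{Q_i(q^{-2}z)\,\Pi_i(qz)} .
\end{equation}
For $\mu\notin\N$ this is the left side of \eqref{BA}. Adding a polynomial in $z$ to the action changes the $Q_j$ and $R$, but the changes cancel in $\mf a_i$. On $\mc D$ we have $|\mf a_i(z)|=1$ for real $z$.

The functions $\widetilde Q^{(i)}$ of \cite{MRV} are defined only for non-resonant $\ell$, so we use a $TQ$-relation instead of the $Q\widetilde Q$-system.

\begin{proposition}
On $\mc D_\C$ there are entire functions $T_i$ such that
\begin{equation}\label{TQ}
T_i(z)Q_i(z)=e^{\pi\ii\alpha_i(P)}\,Q_i(q^{-2}z)\,\Pi_i(qz)\,\big(1+\mf a_i(z)\big).
\end{equation}
\end{proposition}

\begin{proof}
For solutions in $V_i$ put $\mc W(\Psi,\widetilde\Psi)=(\otimes_{j\sim i}\xi_j)\big(\mm_i(\Psi\wedge\widetilde\Psi)\big)$. Up to a scalar, this is the determinant formed by the components of $g\Psi$ and $g\widetilde\Psi$ along $v_i$ and $f_iv_i$. The linear relation among three vectors of $\C^2$ gives
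\[
\mc W(\Psi_i^{[-2]},\Psi_i^{[2]})\,\xi_i(\Psi_i)=\mc W(\Psi_i,\Psi_i^{[2]})\,\xi_i(\Psi_i^{[-2]})+\mc W(\Psi_i^{[-2]},\Psi_i)\,\xi_i(\Psi_i^{[2]}).
\]
By \eqref{Psi} and \eqref{shift}, the two determinants on the right are
\[
c_i\,e^{\mp\pi\ii(2\omega_i-\alpha_i)(P)}\,\Pi_i(q^{\pm1}z).
\]
Using \eqref{shift} again we get \eqref{TQ}, with $T_i=c_i^{-1}\mc W(\Psi_i^{[-2]},\Psi_i^{[2]})$.
\end{proof}

Set
\[
c=\frac{\Gamma(\mu-1/h)}{\Gamma(\mu)\,\Gamma(1-1/h)}>0 .
\]
For $z\notin[0,\infty)$, the function $p$ has no zeros on the real $s$-axis. So $S$ continues along this axis and has a finite limit $S(-\infty,z)$.

\begin{theorem}\label{asy}
Let $(k,P)\in\mc D_\C$. The following hold as $z\to\infty$, and (a) and (b) hold locally uniformly in $(k,P)$.
\begin{enumerate}[(a)]
\item There are continuous $C_i(k,P)\ne0$ such that, for $|\arg(-z)|\le\pi-\e$,
\[
Q_i(z)=C_i\,(-z)^{-\omega_i(P)/k}\,e^{-\lambda_iS(-\infty,z)}\,(1+o(1)).
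\]
If $\mu\notin\N$, the unmodified action has $-S(-\infty,z)=\dfrac{\pi c}{\sin\pi\mu}(-z)^\mu$.
\item In a sufficiently thin sector around the positive axis,
\[
\mf a_i(z)=\exp\big(2\pi\ii\,(\lambda_ic\,z^\mu-\omega_i(P)/k)\big)\,(1+o(1)).
\]
\item $Q_i$ has order at most $\mu$.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) Put $\zeta=-z$ and $\varphi=\arg\zeta$. For real $s$ we have $|\arg p|\le\pi-\e$ and $|p|\ge C^{-1}(e^s+|\zeta|e^{ks})$. Define $u$ by $|\zeta|e^{ks}=k^he^u$. Then
\[
\tilde p=k^{-h}p=e^{u+\ii\varphi}+\delta\,e^{u/k},\qquad\text{where }\delta\to0\text{ as }\zeta\to\infty .
\]
The function $\widetilde\Psi(u)=e^{\lambda_iS(-\infty,z)}k^{-\rho}\Psi_i(s,z)$ solves $\widetilde\Psi'+(P/k+f+\sigma_i\tilde pf_0)\widetilde\Psi=0$. Lemma \ref{wkb} applies on a half-line $u\ge u_0$ with uniform constants, and gives
\[
\widetilde\Psi(u)=\exp\Big(-\lambda_i\int_{-\infty}^u\tilde p^{1/h}\Big)\,\tilde p^{\rho/h}\big(\psi_i+O(e^{-u/h})\big).
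\]
Let $\zeta\to\infty$ along a sequence on which $\varphi$, $k$ and $P$ converge. The estimate bounds $\widetilde\Psi(u_0)$ and is inherited by every limit of $\widetilde\Psi$. By uniqueness, $\widetilde\Psi(u)\to\Psi_i^0(u+\ii\varphi)$, where $\Psi_i^0$ is the solution of Proposition \ref{sub} for $z=0$ and parameter $P/k$.

At the same time $k^{-\rho}g(\sigma_ie^s,\sigma_ize^{ks})k^\rho\to\tilde g(\sigma_ie^{u+\ii\varphi})$, where $\tilde g(a)=k^{-\rho}g(0,-k^ha)k^\rho$. This germ satisfies the hypothesis of Corollary \ref{nz} with parameter $P/k$. Therefore $\zeta^{\omega_i(P)/k}e^{\lambda_iS(-\infty,z)}Q_i(z)$ tends to the non-zero constant
\[
C_i=k^{\omega_i(\rho+hP/k)}\,e^{\omega_i(P/k)u}\,\big\langle v_i^*,\tilde g(\sigma_ie^u)\Psi_i^0(u)\big\rangle .
\]
Since the sequence was arbitrary, the convergence is uniform.

For $\mu\notin\N$ and $\zeta>0$, substitute $e^{(1-k)s}=\zeta y$. Then $-S(-\infty,z)$ is the finite part at infinity of
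\[
\frac{\zeta^\mu}{1-k}\int_0^\infty y^{k\mu-1}(1+y)^{1/h}dy=\frac{\zeta^\mu\,\Gamma(k\mu)\Gamma(-\mu)}{(1-k)\,\Gamma(-1/h)}=\frac{\pi c}{\sin\pi\mu}\,\zeta^\mu ,
\]
where we used $k\mu=\mu-1/h$. The formula extends analytically in $\zeta$.

(b) Apply (a) to the four factors of \eqref{a}, with $-q^{\pm2}=e^{\pm\pi\ii(1-2k)}$ and $-q^{\mp1}=e^{\pm\pi\ii k}$. The prefactor and the powers of $-z$ contribute $e^{-2\pi\ii\omega_i(P)/k}$, because
\[
\alpha_i+\tfrac{1-2k}{k}\,\omega_i+(2\omega_i-\alpha_i)=\omega_i/k .
\]
For $\mu\notin\N$, the terms coming from $S$ and $R$ contribute $e^{2\pi\ii\lambda_icz^\mu}$, because
\begin{equation}\label{trig}
\sin\pi(1-2k)\mu+2\cos(\pi/h)\sin\pi k\mu=\sin\pi\mu .
\end{equation}
This contribution is unchanged when a polynomial is added to $S$. It is therefore continuous in $k$, and the formula holds for $\mu\in\N$ too.

(c) Define $s_1$ by $e^{(1-k)s_1}=2|z|$. Lemma \ref{wkb} applies on $[s_1,\infty)$ uniformly in $z$, and gives $\log|\Psi_i(s_1)|\le C|z|^\mu\log|z|$. Choose $s_0$ so that $|z|e^{ks_0}$ is a small constant. The interval $[s_0,s_1]$ has length $O(\log|z|)$, and on it $|z|^{-\mu\rho}\Psi_i$ solves an equation with coefficients $O(|z|^\mu)$. Evaluating $\xi_i$ at $s_0$ gives $\log|Q_i(z)|\le C|z|^\mu\log|z|$.
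\end{proof}

\section{The zeros of the spectral determinants}\label{s6}

Suppose that $(k,P)\in\mc D$ and that all zeros of all the $Q_j$ are positive. Since $q,q^2\ne1$, no factor in \eqref{a} vanishes on $[0,\infty)$. We then define the \emph{counting function} $Z_i$ as the continuous real function on $[0,\infty)$ with
\[
\mf a_i=e^{2\pi\ii Z_i},\qquad Z_i(0)=-\alpha_i(P).
\]
By \eqref{TQ}, its value at a zero of $Q_i$ lies in $\frac12+\mathbb Z$. We call this value the \emph{quantum number} of the zero.

\begin{theorem}\label{main}
Let $\mf g$ be of $ADE$ type and $(k,P)\in\mc D$. Each $Q_i$ has infinitely many zeros $z_{i,0}<z_{i,1}<\cdots$, and all its zeros are positive and simple. They are real analytic functions on $\mc D$ and satisfy
\begin{equation}\label{quant}
Z_i(z_{i,m})=m+\tfrac12,\qquad m=0,1,2,\dots
\end{equation}
Moreover, $\lambda_ic\,z_{i,m}^\mu=m+\frac12+\omega_i(P)/k+o(1)$ as $m\to\infty$.
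\end{theorem}

\begin{theorem}\label{sharp}
Fix $k\in(0,1)$. If $(k,P)$ tends from inside $\mc D$ to a boundary point $(k,P_*)$, then $\min_iz_{i,0}\to0$.
\end{theorem}

\begin{example}\label{ex}
For $A_1$ and $M=1$ we have $q=\ii$, $\mu=1$ and $R=-\pi z$, so $Z_1=z-\alpha_1(P)$. With $\alpha_1(\ell)=2l$, $w=1$ and $E=4z$, equation \eqref{quant} gives $E_m=4m+2l+3$, the spectrum of the radial harmonic oscillator. Condition \eqref{range} reads $l>-\frac32$.
\end{example}

Before the proofs we give a consequence for complex parameters.

\begin{corollary}\label{complex}
Fix $k$. The tube $\{P:(k,P)\in\mc D_\C\}$ contains a closed analytic subset without real points, outside which the following holds for all $i$. At every zero of $Q_i$, all factors in \eqref{a} are non-zero and $\mf a_i=-1$.
\end{corollary}

\begin{proof}
Consider the analytic set of pairs $(P,z)$ such that, for some $i$, both $Q_i(z)$ and one of the factors in \eqref{a} vanish. By Theorem \ref{asy}(a), the arguments of the large zeros of each $Q_j$ tend to $0$, locally uniformly in $P$. So the projection of this set to the tube is proper. Its image is analytic by Remmert's proper mapping theorem, and has no real points by Theorem \ref{main}. Outside the image, \eqref{TQ} gives the claim.
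\end{proof}

The choice $w=w_\ell$ of \cite{MRV} always leads to a point of $\mc D_\C$, because $\Re(w_\ell\beta)(\ell)\ge0$ and $(w_\ell\beta)(\rho)\ge1-h$ for $\beta>0$.

\subsection{Proof of Theorem \ref{main}}
Call a point of $\mc D$ \emph{good} if, for every $i$, the zeros of $Q_i$ are positive and simple and have pairwise distinct quantum numbers.

\begin{lemma}\label{large}
For every compact subset of $\mc D$ there is $\varrho>0$ such that, for all parameters in it:
\begin{enumerate}[(a)]
\item the zeros of $Q_i$ with $|z|\ge\varrho$ are positive and simple;
\item $\frac{z}{2\pi\ii}\,\mf a_i'/\mf a_i\ge1$ on $[\varrho,\infty)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\delta$ be small, and let $Z$ be a branch of $\frac1{2\pi\ii}\log\mf a_i$ for $|\arg z|<2\delta$ and $|z|$ large. Theorem \ref{asy}(b) and Cauchy's estimates give $zZ'=\lambda_ic\mu z^\mu+o(1)$ for $|\arg z|\le\delta$. So $\Re(zZ')\ge1$ there, once $|z|\ge\varrho$. As $Z$ is real on the axis, (b) follows. Moreover $\Im Z$ is strictly increasing in $\arg z$. Hence the zeros of $1+\mf a_i$ in this region are real and simple, and by \eqref{TQ} so are those of $Q_i$. By Theorem \ref{asy}(a), $Q_i$ has no large zeros outside the sector.
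\end{proof}

\begin{lemma}\label{clopen}
The set of good points is open and closed in $\mc D$. Within it, the set where a given half-integer is a quantum number of $Q_i$ is open and closed.
\end{lemma}

\begin{proof}
On the set of parameters for which all zeros are positive, $Z_i$ depends continuously on the parameters, locally uniformly on $[0,\infty)$.

Consider a convergent sequence of good points. By Hurwitz's theorem and Corollary \ref{nz}, at the limit all zeros are positive. Two zeros of the limit function, counted with multiplicity, are limits of zeros whose quantum numbers differ by at least $1$. So their quantum numbers also differ by at least $1$. In particular the zeros are simple, and the limit point is good.

Next take a good point, and $\varrho$ as in Lemma \ref{large} for a compact neighbourhood of it. Since $Z_i$ increases to $+\infty$ on $[\varrho,\infty)$, we can enlarge $\varrho$ so that, at the given point, $Q_i(\varrho)\ne0$ and $Z_i(\varrho)$ exceeds the quantum numbers of all zeros in $(0,\varrho)$. At nearby points the zeros in $|z|<\varrho$ remain positive and simple, by Rouch\'e's theorem and the reality of $Q_i$. Thus all zeros are positive and simple. The quantum numbers of those in $(0,\varrho)$ do not change, and remain smaller than $Z_i(\varrho)$. The other quantum numbers are distinct and larger than $Z_i(\varrho)$, by Lemma \ref{large}(b). So nearby points are good.

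This argument also shows that each quantum number persists under small deformations. Finally, by Lemma \ref{large}(b), zeros with a fixed quantum number stay bounded along a convergent sequence of good points. Any limit of them is a zero with the same quantum number.
\end{proof}

We now look for one good point. For $k=\frac13$ we have $\mu<1$ and $q=e^{2\pi\ii/3}$. The next lemma adapts the reality argument of \cite{DDT2,Sh}.

\begin{lemma}\label{third}
Let $(\frac13,P)\in\mc D$, and suppose that all zeros of all the $Q_j$ satisfy $|\arg z|<\pi/3$. Then this point is good, and each $Z_i$ is strictly increasing.
\end{lemma}

\begin{proof}
By Theorem \ref{asy}, the real entire function $F=Q_i\Pi_i$ is non-constant and of order less than $1$. It therefore has zeros $y$, and $F=F(0)\prod_y(1-z/y)$. Since $q^2=q^{-1}$,
\[
\mf a_i(z)=e^{-2\pi\ii\alpha_i(P)}\frac{F(q^{-1}z)}{F(qz)}=e^{-2\pi\ii\alpha_i(P)}\prod_y\frac{1-z/(qy)}{1-z/\overline{qy}} .
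\]
All the points $qy$ lie in the upper half-plane. So $|\mf a_i|<1$ in the upper half-plane, $|\mf a_i|>1$ in the lower one, and $\arg\mf a_i$ has positive derivative on the real axis. Hence the zeros of $1+\mf a_i$ are real and simple. As $F(qz)\ne0$ for $|\arg z|<\pi/3$, the claim follows from \eqref{TQ}.
\end{proof}

\begin{lemma}\label{start}
Let $k=\frac13$ and $P=NP_0$, with $N$ large. Then all zeros of all the $Q_i$ satisfy $|\arg z|<\pi/4$.
\end{lemma}

\begin{proof}
Since $P_0$ is dominant, $(k,P)\in\mc D$. Let $z\ne0$, $|\arg(-z)|\le3\pi/4$, and let $s$ be real. Then $|\arg p|\le3\pi/4$ and $|p'|\le C|p|$, where $C$ is independent of $z$ and $N$. Put $\tau=(N^h+|p|)^{1/h}$ and $U=\tau^{-\rho}\Psi_i$. Then
\[
-U'=\tau KU+\frac{\tau'}{\tau}\rho\,U,\qquad K=\frac N\tau P_0+f+\sigma_i\frac{p}{\tau^h}f_0,\qquad \Big|\frac{\tau'}\tau\Big|+\|K'\|\le C .
\]
The matrix $K$ stays in the compact set of all $tP_0+f+\sigma_i\tilde pf_0$ with $t\ge0$, $t^h+|\tilde p|=1$, and $\tilde p$ in the closed sector $|\arg\tilde p|\le3\pi/4$. Lemma \ref{gap} applies on this set. Let $\kappa$ be the eigenvalue it provides and $\pi_K$ the spectral projector. The Hermitian form
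\[
H_K(U)=|\pi_KU|^2-\int_0^\infty\big|e^{t(K-\kappa)}(1-\pi_K)U\big|^2dt
\]
is smooth in $K$ on a neighbourhood of the compact set. Along the solution,
\[
-\frac{d}{ds}H_K(U)=\tau\,|(1-\pi_K)U|^2+2\tau\,\Re\kappa\;H_K(U)+O(|U|^2).
\]
Where $H_K(U)=0$ we have $|U|\le C|(1-\pi_K)U|$. Since $\tau\ge N$, the right side is then positive, provided $N$ exceeds a constant independent of $z$.

As $s\to+\infty$, we have $K\to\Lambda_i$, and the line spanned by $U$ tends to $\C\psi_i$. So $H_K(U)>0$ for large $s$. At a largest zero of $H_K(U)$ its derivative would be non-negative, which we have just excluded. Hence $H_K(U)>0$ for all $s$, and so $|U|\le C|\pi_KU|$.

As $s\to-\infty$, we have $\tau\to N$ and $K\to P_0+f$, for which $\ker\pi_K=\ker v_i^*$. Thus $|\langle v_i^*,\Psi_i\rangle|/|\Psi_i|$ stays bounded away from $0$. Since $g(\sigma_ie^s,\sigma_ize^{ks})\to1$, we get $Q_i(z)\ne0$.
\end{proof}

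By Lemmas \ref{third} and \ref{start} a good point exists. Since $\mc D$ is connected, Lemma \ref{clopen} shows that every point is good, and that the set of quantum numbers of $Q_i$ is the same at all points. It remains to compute this set once.

\begin{lemma}\label{count}
Equation \eqref{quant} holds at $(k,P)=(\frac13,0)$.
\end{lemma}

\begin{proof}
At any point of $\mc D$, the functions $\log(Q_j(z)/Q_j(0))$ are holomorphic off the positive axis. We may therefore take logarithms in Theorem \ref{asy}(a), with one constant term on the whole sector. These constants cancel in \eqref{a}, and we get
\begin{equation}\label{Zas}
Z_i(z)=\lambda_ic\,z^\mu-\omega_i(P)/k+o(1),\qquad z\to+\infty .
\end{equation}

At $(\frac13,0)$, the function $Z_i$ increases from $Z_i(0)=0$, by Lemma \ref{third}. So the zeros of $Q_i$ are among the points $y_m=Z_i^{-1}(m+\frac12)$, $m\ge0$. Let
\[
d(y)=\#\{m:y_m\le y\}-\lambda_ic\,y^\mu .
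\]
This function is bounded, and is $O(y^\mu)$ at $0$. By \eqref{Zas}, $\lambda_icy_m^\mu=m+\frac12+o(1)$, so $\int_{y_m}^{y_{m+1}}d(y)\,dy/y=o(1/m)$. Hence, as $\zeta\to+\infty$,
\begin{align*}
\sum_{m\ge0}\log\Big(1+\frac\zeta{y_m}\Big)-\frac{\pi\lambda_ic}{\sin\pi\mu}\zeta^\mu
&=\int_0^\infty\frac{\zeta\,d(y)}{y(y+\zeta)}\,dy\\
&=\int_1^\zeta d(y)\frac{dy}y+O(1)=o(\log\zeta).
\end{align*}
The same sum, restricted to the zeros of $Q_i$, equals $\log(Q_i(-\zeta)/Q_i(0))$. By Theorem \ref{asy}(a) this is $\frac{\pi\lambda_ic}{\sin\pi\mu}\zeta^\mu+O(1)$. If some $y_m$ were not a zero, the two sums would differ by at least $\log\zeta-O(1)$. So every $y_m$ is a zero.
\end{proof}

Each $Q_i$ therefore has infinitely many zeros at every point of $\mc D$. The $m$-th zero is continuous on $\mc D$ by Rouch\'e's theorem, and analytic because it is simple. Its quantum number is constant, which proves \eqref{quant}. The last assertion follows from \eqref{Zas}. Theorem \ref{main} is proved. \qed

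\subsection{Proof of Theorem \ref{sharp}}
It suffices to prove the claim along a subsequence of any sequence $P_n\to P_*$.

We first show that the vector $\Xi_n$ of \eqref{Xi} tends to infinity. There are positive root vectors $E_\beta$, with $E_\theta=f_0$, such that $[f_j,E_\beta]=E_{\beta-\alpha_j}$ whenever $\beta-\alpha_j$ is a root; this is Lusztig's canonical basis, see \cite{Ge}. Up to sign, the $E_\beta$-component of $\Xi$ is
\[
\sum\ \prod_{l}\frac1{k+\beta_l(P)},
\]
summed over the chains of roots $\theta=\beta_0,\beta_1,\dots,\beta$ that descend by simple roots. At least one chain exists, and on $\mc D$ all terms are positive. Taking $\beta$ with $\beta(P_*)=-k$, we get $\e_n=|\Xi_n|^{-1}\to0$.

Pass to a subsequence with $\e_n\Xi_n\to\Xi_*\ne0$. By the uniformity in \eqref{fix}, the functions $g(a,\e_nb)$ converge near the origin to a $B_+$-valued function $g_*(a,b)$. It depends non-trivially on $b$, because $\Xi_*\ne0$, and it transforms $\partial+P_*+f+af_0$ into $\partial+P_*+F$ with $F\in\mf n_-$.

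Let $\mc T(s)\in G$ be the transport from $0$ to $s$ for \eqref{ode} with $P=P_*$, $z=0$ and sign $+1$. The covectors
\[
\eta_i(z)=e^{\omega_i(P_*)s}\,v_i^*\circ g_*(e^s,ze^{ks})\,\mc T(s),\qquad \Re s\ll0,
\]
are independent of $s$ and entire in $z$. Taking $s=-k^{-1}\log|z|-C$ shows that they grow polynomially, so they are polynomials. They are not all constant, since an element $g_*$ of $B_+$ is determined by the covectors $v_i^*\circ g_*$.

Replacing $s$ by $s+2\pi\ii$ gives $\eta_i(z)=e^{2\pi\ii\omega_i(P_*)}\eta_i(e^{2\pi\ii k}z)\circ\mc M$. So the leading coefficient of each $\eta_i$ is an eigenvector of $\mc M$. By compactness of the flag variety, these coefficients are multiples of $v_i^*\circ\gamma$ for a single $\gamma\in G$. Hence $\gamma\mc M\gamma^{-1}\in B_-$, and by Lemma \ref{opp} the polynomial $\langle\eta_i(z),\Phi_i(0)\rangle$ has the same degree as $\eta_i$. For some $i$ it therefore has a zero.

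By \eqref{shift}, this polynomial is the locally uniform limit of $Q_i(\e_nz)$ if $\sigma_i=1$, and of $e^{\pi\ii\omega_i(P_n)}Q_i(q^{-1}\e_nz)$ if $\sigma_i=-1$. By Hurwitz's theorem, $z_{i,0}=O(\e_n)$. \qed

\section{The ground state}\label{s7}

In this section $M>1$, so that $k<\frac12$ and $\mu<1$. For $0<a<1$ let
\[
\phi_a(t)=\tfrac1\pi\arg(1+e^{t+\pi\ii a}),\qquad\text{and put}\quad \phi_{ij}=\delta_{ij}\phi_{1-2k}+B_{ij}\phi_k .
\]
We have $\phi_a'>0$, $\phi_a(t)+\phi_a(-t)=a$, and $\phi_a(t)\sim\pi^{-1}e^t\sin\pi a$ as $t\to-\infty$. Moreover,
\begin{equation}\label{lap}
\int_{-\infty}^\infty\phi_a'(t)\,e^{-\nu t}dt=\frac{\sin\pi a\nu}{\sin\pi\nu},\qquad|\nu|<1 .
\end{equation}
By the Hadamard factorization, \eqref{quant} says that $t_{i,m}=\log z_{i,m}$ solves
\begin{equation}\label{inf}
\sum_{j\in I}\sum_{l\ge0}\phi_{ij}(t_{i,m}-t_{j,l})=m+\tfrac12+\alpha_i(P),\qquad m\ge0 .
\end{equation}
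We compare this system with
\begin{equation}\label{lat}
L_i\,\phi_k(t_{i,m})+\sum_{j\in I}\sum_{l=0}^{n_j-1}\phi_{ij}(t_{i,m}-t_{j,l})=m+\tfrac12+\alpha_i(P),\qquad0\le m<n_i .
\end{equation}
These are the logarithmic Bethe equations, with consecutive quantum numbers, of the twisted trigonometric spin chain having $L_i$ sites in the $i$-th fundamental representation.

\begin{theorem}\label{ground}
Let $(k,P)\in\mc D$ and $k<\frac12$.
\begin{enumerate}[(a)]
\item Every real solution of \eqref{inf} has the form $t_{i,m}=\log z_{i,m}+\mathrm{const}$.
\item Along any sequence of real solutions of \eqref{lat} with $L_i\ge0$, $\max_iL_i\to\infty$ and $\min_in_i\to\infty$, we have $e^{t_{i,m}-t_{1,0}}\to z_{i,m}/z_{1,0}$ for all $i$ and $m$.
\end{enumerate}
\end{theorem}

For $A_1$ and prescribed asymptotics, uniqueness was proved in \cite{Av} for two special twists and in \cite{CM} for large twist. The last step in the proof of (a) is the monotonicity used in \cite{Av}.

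\begin{proof}
(a) Convergence of \eqref{inf} implies $\sum_le^{-t_{j,l}}<\infty$. So $u_i(t)=\sum_{j,l}\phi_{ij}(t-t_{j,l})$ is finite, positive and increasing. Let $N_i(t)=\#\{m:t_{i,m}\le t\}$. By \eqref{inf}, $N-u$ is bounded. Also $u=K*N$, with the non-negative matrix kernel $K=(\phi_{ij}')$.

The matrix $\int K=(1-2k)+kB$ has the eigenvector $(\lambda_i)$, with eigenvalue less than $1$. So convolution with $K$ is a contraction for the norm $\sup_{i,t}|v_i(t)|/\lambda_i$. Let $v$ be the bounded solution of $v-K*v=K*(N-u)$. Then $H=u-v$ is bounded below and satisfies $H=K*H$. Iterating this identity gives $H\ge0$.

The function $\bar H=\sum\lambda_iH_i$ solves $\bar H=\bar K*\bar H$, with $\bar K=\phi_{1-2k}'+2\cos(\pi/h)\phi_k'$. Deny's theorem \cite{De} states that, for a positive kernel $\bar K$, every continuous non-negative solution of such an equation is a positive superposition of the exponentials $e^{\nu t}$ with $\int\bar Ke^{-\nu t}dt=1$. This integral is even and strictly convex in $\nu$, and it equals $1$ at $\nu=\mu$ by \eqref{lap} and \eqref{trig}. Since $\bar H$ is bounded at $-\infty$, it is a multiple of $e^{\mu t}$.

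Consider the component of $H$ along another eigenvector of $B$, with eigenvalue $b$. It is $O(e^{\mu t})$ on the whole line, and is fixed by convolution with $\phi_{1-2k}'+b\,\phi_k'$. The modulus of this kernel is strictly less than $\bar K$, so the component vanishes. We conclude that $N_i(t)=C\lambda_ie^{\mu t}+O(1)$, with $C>0$.

By Theorem \ref{main}, after a common translation the differences $\delta_{i,m}=t_{i,m}-\log z_{i,m}$ tend to $0$. Suppose that their supremum is positive. It is then attained at some $(i,m)$, and $t_{i,m}-t_{j,l}\ge\log(z_{i,m}/z_{j,l})$ for all $(j,l)$, strictly for large $l$. This is impossible, as both families satisfy \eqref{inf}. In the same way the infimum is not negative, so all $\delta_{i,m}$ vanish.

(b) Let $t_*$ be the smallest root. Since $L_i\phi_k(t_*)\le\frac12+\alpha_i(P)$, we have $t_*\to-\infty$. Translate all roots by $-t_*$, and put
\[
u_i(t)=L_i\phi_k(t+t_*)+\sum_{j,l}\phi_{ij}(t-t_{j,l}).
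\]
This function is increasing, so $t_{i,m}$ increases with $m$ and $u_i(0)\le\frac12+\alpha_i(P)$. Hence $L_ie^{t_*}$ and $\sum_le^{-t_{j,l}}$ are bounded.

Pass to a subsequence along which $L_ie^{t_*}$ converges, $t_{j,l}\to t^\infty_{j,l}\in[0,\infty]$, and the measures $\sum_le^{-t_{j,l}}\delta_{t_{j,l}}$ converge weakly on $[0,\infty]$. The function $e^{t'}\phi_a(t-t')$ extends continuously to $t'=\infty$. Therefore, locally uniformly,
\[
u_i(t)\to u_i^\infty(t)=A_ie^t+\sum_{t^\infty_{j,l}<\infty}\phi_{ij}(t-t^\infty_{j,l}),\qquad A_i\ge0 .
\]
If $A_i>0$, then $A_ie^{t^\infty_{i,m}}\le m+\frac12+\alpha_i(P)$ for all $m$. This contradicts $\sum_me^{-t^\infty_{i,m}}<\infty$, so $A_i=0$.

Let $d_i$ be the number of finite $t^\infty_{i,m}$; not all $d_i$ vanish. If one $d_i$ is finite, then $u_i^\infty\le d_i+\frac12+\alpha_i(P)$. So $d_j$ is finite for $j\sim i$, and hence for all $j$. Put $d=\sum d_i\alpha_i$. Summing the limiting equations and using $\phi_a(t)+\phi_a(-t)=a$, we obtain
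\[
d(P)=-\tfrac k2\,(d,d),\qquad\text{where }(\alpha_i,\alpha_j)=C_{ij}.
\]
Write $d$ as a sum of the least possible number $n$ of positive roots. Their pairwise scalar products are non-negative, since otherwise two of them would add up to a root. So $(d,d)\ge2n$ and $d(P)\le-kn$, contrary to $(k,P)\in\mc D$.

Thus all $t_{i,m}^\infty$ are finite and solve \eqref{inf}. By (a) the limit does not depend on the subsequence, and (b) follows.
\end{proof}

\begin{remark}
The derivation of the nonlinear integral equation in \cite[Section 6]{DDT1} uses a second assumption: near the positive axis, $1+\mf a_i$ vanishes only at the zeros of $Q_i$. For $M>1$, Theorem \ref{main} shows that $\mf a_i$ is a Blaschke product for the upper half-plane, so $1+\mf a_i$ has only real zeros and $Z_i$ increases from $-\alpha_i(P)$. By \eqref{quant}, the assumption holds if $\alpha_i(P)<\frac12$ and fails if $\alpha_i(P)>\frac12$.
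\end{remark}

\section{The $\mf g$-Airy function}\label{s8}

Let $\ell=0$ and $Mh=1$. The subdominant solution of \eqref{L} in $V_i$ is then $\mc A_i(x-E)$, where $\mc A_i$ is the $\mf g$-Airy function of \cite{MRV}.

\begin{corollary}
For every $i\in I$ and $w\in W$, all zeros of the component of weight $w\omega_i$ of $\mc A_i(x)$ are negative and simple. In particular, for $n\ge2$ and $0\le j\le n-1$, all zeros of
\[
\int_{e^{-\pi\ii/(n+1)}\infty}^{e^{\pi\ii/(n+1)}\infty}t^j\exp\Big(\frac{t^{n+1}}{n+1}-xt\Big)\,dt
\]
are negative and simple.
\end{corollary}

\begin{proof}
Condition \eqref{range} holds at $\ell=0$ for every $w$. Letting $\ell\to0$ in Remark \ref{same}, we find that the value of $\xi_i$ at $x=0$ is a constant multiple of $v^*_{w\omega_i}$. The constant is non-zero, because the equation is now regular at $x=0$. So $Q_i$ is proportional to $\langle v^*_{w\omega_i},\mc A_i(-E)\rangle$, and Theorem \ref{main} applies. Up to a constant, the integrals are the components of $\mc A_1$ in type $A_{n-1}$ \cite[Section 6]{MRV}.
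\end{proof}

\end{document}
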